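# Dirichlet process mixtures recover finite mixing measures without strong identifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the posterior of the mixing measure in a Dirichlet process mixture when the data come from a mixture with $K$ components. Contraction rates for this problem are normally derived from an inverse bound between densities and mixing measures. No such bound exists for Gaussian mixtures with component-specific means and covariances and a normal–inverse-Wishart baseline, because the mixing measure is not identifiable. We prove that the posterior nevertheless recovers the true weights, means and covariances at rate $n^{-1/2+\delta}$, for every $\delta>0$ and every concentration parameter. The theorem covers general kernels, and its identifiability assumptions concern only finite mixtures and first derivatives. We then allow the true components to merge or vanish. For analytic kernels on a compact set the posterior contracts at a uniform polynomial rate. For smooth location families and other complete kernels it attains the minimax rate, up to logarithms, in every dimension.

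## 1 Introduction

A kernel $\{f_\theta\}$, with $\theta\in\Theta\subset\mathbb R^D$, and a mixing measure $P$ define the density $Pf=\int f_\theta\,P(d\theta)$. When components represent subpopulations, the target of inference is $P$. The default Bayesian nonparametric choice is to let $P=\sum_{k\ge1}w_k\delta_{\theta_k}$ be a Dirichlet process [7].

Ascolani [1] showed that this posterior recovers a finite mixing measure at a nearly parametric rate, provided $\theta$ is a location parameter in a compact set. That paper leaves other kernels as an open problem, even strongly identifiable ones. The restriction matters, since applications commonly use Gaussian components with $\theta=(\mu,\Sigma)$ and a conjugate baseline [6]. For small $t>0$,
$$N(\mu,\Sigma)=\int N(\mu',\Sigma-tI)\,N(d\mu'\mid\mu,tI).\tag{1}$$
Every finite Gaussian mixture therefore has infinitely many mixing measures, all in the weak support of the prior, and the likelihood cannot separate them. We show that the posterior selects the finite one.

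### Main results

Let the data be i.i.d. from $P^*f$, where $P^*$ has $K$ atoms. Our main result, Theorem 2, gives
$$\Pi\Big(\sum_{k>K}w_k>n^{-1/2+\delta}\ \text{ or }\ W_1(P,P^*)>n^{-1/2+\delta}\ \Big|\ X_{1:n}\Big)\to0$$
for every $\delta>0$. It needs neither strong identifiability, nor identifiability of infinite mixtures, nor a compact parameter space. It applies to the normal–inverse-Wishart model in any dimension.

Our second result, Theorem 3, is uniform in $P^*$ on compact parameter spaces. The rate is polynomial for analytic kernels, including the Gaussian location–scale kernel. For complete kernels, such as location families, it is $n^{-1/(4m-2)}$ up to logarithms, where $m$ is the largest number of true atoms allowed to merge. This is the minimax rate, and the prior depends on none of $n$, $K$ and $m$.

### Structure of the paper

Section 2 contains the model, the assumptions and the main technical result, Theorem 1. Section 3 gives the results on the latent space, and Section 4 lists open problems. Theorem 1 is proved in Section 5. All other proofs are in the Appendix.

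### 1.1 Related works

The inverse bounds of Nguyen [19] give logarithmic Wasserstein rates for Dirichlet process mixtures of Gaussians. Recent work treats an unknown common covariance [2] and local features of infinite location mixtures [18]. Le et al. [15] study how differential equations, such as the heat equation behind (1), destroy identifiability. The closest result to ours is [1], which relies on an inverse bound of Gassiat and van Handel [8] for location families.

For overfitted location–scale Gaussian mixtures, Ho and Nguyen [13] obtain the rates $n^{-1/8}$ and $n^{-1/12}$, in higher-order Wasserstein distances, with one and two extra components. Guha et al. [10] recover the parametric rate by placing a prior on the number of components. Rousseau and Mengersen [21] show that extra components empty out under strong identifiability. We follow [21, 11, 1] in comparing prior masses with a lower bound on the evidence, a viewpoint developed generally by Watanabe [23]. The new ingredient is an anti-concentration estimate for the prior that replaces the inverse bound.

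Minimax rates for finite mixtures are due to Heinrich and Kahn [12]; see [25, 24] for moment methods and multivariate kernels. Ohn and Lin [20] attain them up to logarithms for univariate mixtures, using priors that depend on $n$. Our proof of the minimax rate uses Jacobi matrix coordinates, as in [5, 17], and averages over a rank-one perturbation, as in [22]. Most of the work there goes into the case $D\ge2$.

## 2 General setting

### 2.1 The Dirichlet process

Under the prior $\Pi$, we have $w_k=v_k\prod_{l<k}(1-v_l)$ with independent $v_k\sim\mathrm{Beta}(1,\alpha)$ and $\theta_k\sim P_0$. Given $P$, the observations are i.i.d. from $Pf$. We write $p_0$ for the Lebesgue density of $P_0$.

We use two standard facts [9, Chapter 4]. First, given $P$, the stick-breaking order is a size-biased ordering of its atoms. Second, $P=G/|G|$, where the atoms $(w,\theta)$ of $G$ form a Poisson process with intensity $\alpha w^{-1}e^{-w}dw\,P_0(d\theta)$, and the total mass $|G|$ is independent of $P$. Requiring $1\le|G|\le2$ therefore multiplies prior and posterior probabilities of events for $P$ by a fixed constant.

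For $Q=\sum_{i=1}^jw_i\delta_{\theta_i}$ put $\nu(dQ)=\prod_i w_i^{-1}dw_i\,d\theta_i$. The Mecke equation [14, Chapter 4] states that, for $\Xi\ge0$,
$$\mathbb E\sum_{Q}\Xi(Q,G-Q)=\alpha^j\int\mathbb E\,\Xi(Q,G)\,e^{-|Q|}\prod_ip_0(\theta_i)\,\nu(dQ),\tag{2}$$
where the sum runs over ordered $j$-tuples of distinct atoms of $G$.

Let $f^*=P^*f$ and
$$\ell(P)=\sum_{i\le n}\log\frac{Pf}{f^*}(X_i),\qquad Z_n=\int e^{\ell}\,d\Pi,\qquad\epsilon=\frac{(\log n)^2}{\sqrt n}.$$
We write $d_H(g,g')=\|\sqrt g-\sqrt{g'}\|_2$. The distance $W_1$ uses the cost $\min(1,|\theta-\theta'|)$, which on compact sets is equivalent to the usual cost. An event holds *a posteriori* if its posterior probability tends to one in probability. Constants $C,c>0$ do not depend on $n$ and may change from line to line.

### 2.2 Assumptions

- **(A1)** The data are i.i.d. from $f^*$, where $P^*=\sum_{k=1}^Kw_k^*\delta_{\theta_k^*}$ has distinct atoms and positive weights.
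- **(A2)** $p_0$ is bounded, and is bounded away from zero on a neighbourhood of each $\theta_k^*$.
- **(A3)** For large $R$ there are increasing compact convex sets $\Theta_R\subset\Theta\cap\{|\theta|\le R\}$ that contain these neighbourhoods and satisfy $P_0(\Theta\setminus\Theta_R)\le R^{-c}$.

The conditions on the kernel are as follows, again for large $R$.

- **(B1)** The map $\theta\mapsto f_\theta\in L^1$ is $C^2$, and its first two derivatives have norm at most $R$ on $\Theta_R$. The map $\theta\mapsto\sqrt{f_\theta}\in L^2$ is Lipschitz near each $\theta_k^*$.
- **(B2)** For every $j$ there is $L$ such that, whenever $\theta_1,\dots,\theta_j\in\Theta_R$ are at mutual distances at least $1/R$,
$$\Big\|\sum_i(a_if_{\theta_i}+b_i\cdot\nabla f_{\theta_i})\Big\|_1\ge R^{-L}\sum_i(|a_i|+|b_i|).$$
- **(B3)** For every $j$, if $P_l$ has at most $j$ atoms and $\|P_lf-f^*\|_1\to0$, then $P_l\to P^*$ weakly.
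- **(B4)** With $\bar F_\theta(u)=\int f_\theta\mathbf 1\{f_\theta>uf^*\}$, the limit $\kappa(\theta)=\lim_{u\to\infty}\min\{1,-\log\bar F_\theta(u)/\log u\}$ exists for $P_0$-almost every $\theta$.

Condition (B2) is a quantitative form of first-order identifiability. Condition (B4) holds with $\kappa=1$ whenever $\int f_\theta^2/f^*<\infty$, but it also allows much heavier likelihood ratios.

Call a kernel *regular analytic* if, on an open neighbourhood of $\Theta$, the map $\theta\mapsto f_\theta\in L^1$ is real analytic and the functions $f_{\theta_i},\partial_af_{\theta_i}$ are linearly independent for any finitely many distinct $\theta_i$.

**Proposition 1.** *Assume (A1) and (A2).*

1. *Let $f_\theta$ be the $N(\mu,\Sigma)$ density on $\mathbb R^d$, with $\mu$ and $\Sigma\succ0$ unrestricted. Suppose that $|\mu|+\|\Sigma\|+\|\Sigma^{-1}\|$ has a finite moment of some positive order under $P_0$. Then (A3) and (B1)–(B4) hold.*
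2. *If $\Theta$ is compact and convex and the kernel is regular analytic, then (A3), (B2), (B3) and the first part of (B1) hold.*

Every normal–inverse-Wishart baseline satisfies (A2) and the moment condition.

The next lemma collects standard consequences of a polynomial bound on the evidence.

**Lemma 1.** *Assume (A3) and the bound on first derivatives in (B1). Suppose that $Z_n\ge n^{-b}$ with probability tending to one.*

1. *Events of prior probability $o(n^{-b})$ have vanishing posterior probability.*
2. *For some $N=O(\log n)$, a posteriori $\sum_{k>N}w_k\le n^{-3}$ and $d_H(Pf,f^*)\le\epsilon$.*

*The conclusions are uniform in $P^*$ if the hypothesis is.*

In particular, a posteriori the atoms of weight at most $t$ have total mass at most $Nt+n^{-3}$.

### 2.3 The main technical result

Define
$$\tau(\theta)=\frac1{1+\kappa(\theta)},\qquad\bar\tau=\int\tau\,dP_0,\qquad\lambda=\frac{K(D+1)-1}{2}+\alpha\bar\tau.$$
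Roughly, $n^{-\tau(\theta)}$ is the weight at which an extra atom at $\theta$ becomes detectable. Such thresholds are familiar from sparse mixture testing [4].

The *$R$-thinning* of $P$ examines, in decreasing order of weight, the atoms in $\Theta_R$ that are heavier than $\epsilon$. It keeps an atom if its distance from all atoms already kept exceeds $R^{-2}$. Let $u_1\ge u_2\ge\cdots$ be the kept weights, followed by zeros. Every examined atom is within $R^{-2}$ of a kept atom that is at least as heavy. Put
$$E_n=\{d_H(Pf,f^*)\le\epsilon\},\qquad E_n'=E_n\cap\{u_K\ge(\log n)^{-2}\}.$$

**Theorem 1.** *Assume (A1)–(A3) and (B1)–(B4).*

1. *For every $\gamma>0$, $Z_n\ge n^{-\lambda-\gamma}$ with probability tending to one.*
2. *There are constants $L,L_j\ge1$ such that, uniformly in $\log n\le R\le n$, in $M\ge1$ and in Borel sets $A$,*
$$\Pi(E_n,\ u_j\ge n^{-1/4})\le R^{L_j}\,n^{(1+\alpha)/2-j/4+o(1)},\tag{3}$$
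$$\Pi(E_n',\ u_{K+1}>M\epsilon)\le R^{L}M^{-1}\,n^{-\lambda+o(1)},\tag{4}$$
$$\Pi(E_n',\ A\text{ contains an atom heavier than }\epsilon\text{ that is not kept})\le R^{L}P_0(A)\,n^{-\lambda+o(1)}.\tag{5}$$

When $\kappa\equiv1$, the exponent $\lambda$ is that of [1, Theorem 1]. Part 2 shows that every redundant atom lowers the prior mass of a Hellinger ball, even when other atoms cancel its effect on the density.

## 3 Main results on concentration in the latent space

### 3.1 Asymptotic behaviour of the mixing measure

**Theorem 2.** *Assume (A1)–(A3) and (B1)–(B4), and let $\alpha,\delta>0$. A posteriori there is a permutation $\sigma$ of $\{1,\dots,K\}$ such that*
$$\sum_{k>K}w_k+\sum_{k=1}^K\big(|w_{\sigma(k)}-w_k^*|+|\theta_{\sigma(k)}-\theta_k^*|\big)\le n^{-1/2+\delta}.$$
*Moreover, a posteriori $W_1(P,P^*)\le n^{-1/2+\delta}$, and at most $n^{1/2+\delta}$ observations are allocated to components beyond the $K$-th.*

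*Sketch of the proof.* Bound (3) shows that the posterior is close to mixtures of bounded order, and among these $P^*$ is identifiable. Bound (4) removes heavy atoms that are separated from the true ones. Bound (5) removes heavy atoms that are very close to the true ones or far out in $\Theta$. The full proof is in Appendix A.3.

**Corollary 1.** *Theorem 2 holds for the Dirichlet process mixture of multivariate Gaussians with any normal–inverse-Wishart baseline, at every finite Gaussian mixture.*

**Remark 1.** Compactness would not restore a polynomial inverse bound. Truncating the mixing measure in (1) to a fixed ball changes the density by $O(e^{-c/t})$, while its distance from $\delta_{(\mu,\Sigma)}$ remains of order $\sqrt t$. Closeness of densities at a polynomial rate thus gives at best $W_1\lesssim(\log n)^{-1/2}$.

### 3.2 Uniform rates

Theorem 2 is pointwise in $P^*$. For uniform results we use the following conditions.

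- **(C1)** $\Theta$ is compact and convex, and $\Theta_0$ is a compact subset of its interior. The density $p_0$ is bounded, and is bounded away from zero on a neighbourhood of $\Theta_0$.
- **(C2)** $f_\theta(x)$ is positive and smooth in $\theta$. The envelope $H(x)=\|f_\cdot(x)\|_{C^{2K+D+1}(\Theta)}/\inf_\theta f_\theta(x)$ satisfies $\sup_\theta\int H^4f_\theta<\infty$.
- **(C3)** The kernel is *complete*: every polynomial in $\theta$ is a limit in $C^{2K}(\Theta)$ of functions $\theta\mapsto\int t f_\theta$ with $t$ bounded.

Every location family is complete. Indeed, $t(x)=e^{i\xi\cdot x}/\hat f(\xi)$ yields $e^{i\xi\cdot\theta}$ for small $\xi$, and finite differences in $\xi$ approximate monomials. The choice $t(x)=z^x$, with $|z|\le1$, does the same for Poisson kernels. Condition (C2) holds for Gaussian and Student location kernels, and for Poisson kernels with means bounded away from zero.

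Let $\mathcal P_K$ be the set of mixing measures with at most $K$ atoms, all in $\Theta_0$. For $m\le K$ and $r_0>0$, let $\mathcal P_{K,m,r_0}$ be the subset in which no set of diameter $r_0$ contains more than $m$ atoms. Weights may be arbitrarily small, and $\mathcal P_{K,K,r_0}=\mathcal P_K$.

**Theorem 3.** *Assume (C1) and let $\alpha>0$.*

1. *If the kernel is regular analytic, there is $c>0$ such that*
$$\sup_{P^*\in\mathcal P_K}\mathbb E_{P^*}\Pi\big(W_1(P,P^*)>n^{-c}\mid X_{1:n}\big)\to0.$$
2. *Under (C2) and (C3),*
$$\sup_{P^*\in\mathcal P_{K,m,r_0}}\mathbb E_{P^*}\Pi\Big(W_1(P,P^*)^{2m-1}>\frac{(\log n)^{m+11}}{\sqrt n}\ \Big|\ X_{1:n}\Big)\to0.$$

**Remark 2.** The exponent in part 2 is optimal when $\Theta_0$ has an interior point $\theta_0$. For a unit vector $e$, normalize the positive and negative parts of $\sum_l(-1)^l\binom{2m-1}{l}\delta_{\theta_0+l\rho e}$. They have $m$ atoms each and are at $W_1$-distance at least $\rho$. By (C2), their densities have $\chi^2$-divergence $O(\rho^{4m-2})$. No estimator can therefore beat $n^{-1/(4m-2)}$.

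A small $W_1$-neighbourhood in $\mathcal P_K$ of a measure with $K_0$ atoms lies in a class with $m=K-K_0+1$. This gives the local minimax rate $n^{-1/(4(K-K_0)+2)}$ of [12, 24], up to logarithms. Differences of order $2m$ in the same construction show that density contraction alone cannot give more than $n^{-1/(4m)}$.

## 4 Discussion

The Dirichlet process posterior can recover a finite mixing measure that the likelihood does not identify. Our arguments leave three questions open. We have not removed the factor $n^\delta$ from Theorem 2 or the logarithms from Theorem 3. We have not identified the exponent in part 1 of Theorem 3; for Gaussian mixtures with unequal covariances the minimax rate is $n^{-1/(8K-4)}$ [26], and we do not know whether the posterior attains it. Finally, we use throughout that $O(\log n)$ atoms carry almost all the mass, so priors with polynomially decaying weights need a different argument.

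## 5 Proof of Theorem 1

**Detection thresholds.** For $g\ge0$ let $\Psi(g)=\|\sqrt{f^*+g}-\sqrt{f^*}\|_2$. Concavity of the square root makes $\Psi$ subadditive, and $\Psi(wg)\le\sqrt w\,\Psi(g)$ for $w\le1$. Put $\eta=n^{-1/2}/\log n$, and define $a_n$ and $b_n$ by
$$\Psi(a_n(\theta)f_\theta)=\eta,\qquad b_n(\theta)=\sup\{w\le\epsilon:\ w\bar F_\theta(8/w)\le8\epsilon^2\}.$$

**Lemma 2.** *We have*
$$\int\log(1/a_n)\,dP_0\le(\bar\tau+o(1))\log n,\qquad\int\log(1/b_n)\,dP_0\ge(\bar\tau-o(1))\log n.$$
*If $1\le|G|\le2$ and $P\in E_n$, no atom $(w,\theta)$ of $G$ satisfies $b_n(\theta)<w\le\epsilon$.*

*Proof.* Since $\sqrt{1+w}-1\le\Psi(wf_\theta)\le\sqrt w$, we have $\eta^2\le a_n\le3\eta$. If $\kappa'=0$ or $0<\kappa'<\kappa(\theta)$, then
$$\Psi(wf_\theta)^2\le\int\min(wf_\theta,\ w^2f_\theta^2/f^*)=w\int_0^1\bar F_\theta(v/w)\,dv\le C_{\theta,\kappa'}\,w^{1+\kappa'}.$$
Hence $a_n(\theta)\ge n^{-\tau(\theta)-o(1)}$, and dominated convergence gives the first bound.

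If $\kappa(\theta)=1$, then $b_n\le\epsilon=n^{-\tau(\theta)+o(1)}$. Otherwise $w\bar F_\theta(8/w)=w^{1+\kappa(\theta)+o(1)}$ as $w\to0$, so again $b_n\le n^{-\tau(\theta)+o(1)}$. Fatou's lemma gives the second bound.

For an atom $(w,\theta)$ of $G$ we have $Pf\ge wf_\theta/2$. Thus $(\sqrt{Pf}-\sqrt{f^*})^2\ge wf_\theta/8$ on $\{wf_\theta>8f^*\}$. Integration gives $w\bar F_\theta(8/w)\le8\epsilon^2$. ∎

**A local inverse bound.**

**Lemma 3.** *Let $Q=\sum_{i\le j}w_i\delta_{\theta_i}$ and $Q'=\sum_{i\le j}w_i'\delta_{\theta_i'}$ be positive measures on $\Theta_R$, and let $L$ be as in (B2). Suppose that the $\theta_i$ are at mutual distances at least $1/R$ and that $|\theta_i-\theta_i'|\le R^{-L-1}$. Then*
$$\sum_i\big(|w_i-w_i'|+w_i'|\theta_i-\theta_i'|\big)\le2R^L\|Qf-Q'f\|_1.$$

*Proof.* By (B1), $Q'f-Qf$ differs from $\sum_i[(w_i'-w_i)f_{\theta_i}+w_i'(\theta_i'-\theta_i)\cdot\nabla f_{\theta_i}]$ by at most $\frac12R^{-L}\sum_iw_i'|\theta_i-\theta_i'|$ in $L^1$. Apply (B2). ∎

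**Proof of part 1.** Split $G=Q+G'$, where $Q$ contains the atoms with $w>a_n(\theta)$. The two parts are independent.

Consider the event that $Q$ has exactly $K$ atoms, with $|\theta_k-\theta_k^*|\le\eta$ and $|w_k-sw_k^*|\le\eta$ for some $s\in[1,2]$. By (A2) and Lemma 2, its probability is at least
$$c\,\eta^{K(D+1)-1}\exp\Big(-\alpha\int\log(1/a_n)\,dP_0\Big)\ge n^{-\lambda-o(1)}.$$
The properties of $\Psi$ give
$$\mathbb E\,\Psi(G'f)\le\alpha\eta\int\!\!\int_0^{a_n}\sqrt{w/a_n}\,\frac{dw}w\,dP_0=2\alpha\eta,$$
so $\Psi(G'f)\le4\alpha\eta$ with probability at least $1/2$. On both events, (B1) yields
$$d_H(Gf,sf^*)\le d_H(Qf,sf^*)+\Psi(G'f)\le C\eta.$$
After normalization, $B=\{P:d_H(Pf,f^*)\le C\eta\}$ has prior mass at least $n^{-\lambda-o(1)}$.

The average of $(Pf)^{\otimes n}$ under $\Pi(\cdot\mid B)$ is within total variation $C\sqrt n\,\eta\to0$ of $(f^*)^{\otimes n}$. Their ratio is therefore at least $1/2$ with probability tending to one, and in that case $Z_n\ge\Pi(B)/2$. ∎

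**Proof of part 2.** Fix $j$ and numbers $t_1,\dots,t_j,t\in[\epsilon,2]$. We claim that, for some $L_j$,
$$\Pi\big(E_n,\ t_i\le u_i\le2t_i\text{ for }i\le j,\ u_{j+1}\le t\big)\le R^{L_j}n^{1/2-\alpha\bar\tau+o(1)}\Big(\frac t\epsilon\Big)^\alpha\prod_{i\le j}\Big(\frac\epsilon{t_i}\Big)^{D+1}.\tag{6}$$
We also claim an extra factor $P_0(A)$ if the event further requires an atom in $A$ that is heavier than $\epsilon$ and is not kept.

Work on $1\le|G|\le2$. On $E_n$ we have $\|Gf-sf^*\|_1\le C\epsilon$ for some $s$ in a fixed grid of $O(1/\epsilon)$ points. With $L$ from (B2), partition $\Theta_R$ into $R^{O(1)}$ cells of diameter at most $R^{-2L-2}$. By a union bound we may fix $s$ and the cells containing the first $j$ kept atoms, at the cost of a factor $R^{O(1)}/\epsilon$.

Let $Q$ consist of these $j$ atoms of $G$, and let $G'=G-Q$. Let $W$ be the set of points of $\Theta_R$ at distance more than $R^{-2}$ from the chosen cells. Then $P_0(W)=1-o(1)$, uniformly. By the thinning rule and Lemma 2, $G'$ has no atom in
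$$\mathcal V=\{b_n(\theta)<w\le\epsilon\}\cup\{\theta\in W,\ w>2t\}.$$
The set $\mathcal V$ is deterministic. Its Poisson void probability is at most
$$C\exp\Big(-\alpha\int\log(\epsilon/b_n)\,dP_0-\alpha P_0(W)\log(1/t)\Big)\le(t/\epsilon)^\alpha\,n^{-\alpha\bar\tau+o(1)}.\tag{7}$$

Now fix any $G'$. Consider all $Q$ whose atoms lie in the chosen cells, are $R^{-2}$-separated, have weights in $[t_i,4t_i]$, and satisfy $\|Qf+G'f-sf^*\|_1\le C\epsilon$. The densities of any two such $Q$ are within $C\epsilon$ in $L^1$. Lemma 3, with $R^2$ in place of $R$, confines each $w_i$ to an interval of length $CR^{2L}\epsilon$ and each $\theta_i$ to a ball of radius $CR^{2L}\epsilon/t_i$. These $Q$ therefore have $\nu$-measure at most
$$R^{O(1)}\prod_{i\le j}(\epsilon/t_i)^{D+1},\tag{8}$$
whatever $G'$ is. Combining (2), (7) and (8) proves (6).

For the second claim, apply (2) with the additional atom as well. Bound (8) holds uniformly in that atom, and integrating over it gives a factor $CP_0(A)\log n$.

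We now sum (6) over the $O((\log n)^j)$ dyadic choices of $t_1\ge\dots\ge t_j$. Taking $t=2$ gives (3). Here (7) can be replaced by the bound $1$, so the constants in (3) do not depend on $P^*$.

For (4) and (5), fix $J$ with $(J-K-1)(D+1)\ge\alpha$. Let $j$ be the smaller of $J$ and the number of kept atoms. Take $t=\epsilon$ if $j<J$, and $t=2t_J$ if $j=J$. In both cases
$$(t/\epsilon)^\alpha\prod_{K+2\le i\le j}(\epsilon/t_i)^{D+1}\le2^\alpha.$$
On $E_n'$ the first $K$ factors of the product in (6) contribute $\epsilon^{K(D+1)}n^{o(1)}$. Factor $K+1$, if present, is at most $1$, and it is at most $C/M$ when $u_{K+1}>M\epsilon$. This gives (4) and (5). ∎

## A Proofs

### A.1 Proof of Lemma 1

By Fubini's theorem, $\mathbb E_{P^*}[Z_n\Pi(E\mid X_{1:n})]\le\Pi(E)$. This proves part 1, also for events that involve the allocation variables.

We have $\mathbb E\sum_{k>N}w_k=(\alpha/(1+\alpha))^N$. By Markov's inequality and (A3), for suitable $N=O(\log n)$ and $B$, the set
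$$\Big\{\sum_{k>N}w_k\le n^{-3},\ \ \theta_1,\dots,\theta_N\in\Theta_{n^B}\Big\}$$
has complement of prior mass $o(n^{-b})$. Discretizing the first $N$ weights and atoms covers its densities by $e^{C(\log n)^2}$ Hellinger balls of radius $Cn^{-1/2}$.

Each ball that meets $\{d_H(\cdot,f^*)>\epsilon\}$ can be tested against $f^*$ with both errors at most $e^{-cn\epsilon^2}$ [9, Appendix D]. Since $n\epsilon^2=(\log n)^4$, the maximum of these tests has errors $o(n^{-b})$. Applying Fubini's theorem on its acceptance region proves part 2. ∎

### A.2 Proof of Proposition 1

We use Łojasiewicz's inequality [3, Theorem 6.4]. If $g,g'$ are continuous subanalytic functions on a compact subanalytic set, and $g'$ vanishes wherever $g$ does, then $|g'|^L\le C|g|$ for some $L$.

*Part 2.* Take $\Theta_R=\Theta$. Let $\Theta'\supset\Theta$ be a finite union of closed cubes inside the neighbourhood of analyticity. The kernel spans a separable subspace of $L^1$, which admits a bounded injective linear map $\mathcal T$ into $\ell^2$.

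The Gram determinant of the vectors $\mathcal Tf_{\theta_i},\mathcal T\partial_af_{\theta_i}$ is analytic on $(\Theta')^j$ and vanishes only when two points coincide. It is therefore bounded below by a constant times a power of their smallest distance. The same is then true of the smallest eigenvalue, which gives (B2). Compactness and linear independence give (B3).

*Part 1.* Let $T=R^{1/3}$ and $\Theta_R=\{|\mu|\le T,\ T^{-1}I\preceq\Sigma\preceq TI\}$. The first two derivatives have $L^1$ norm $O(T^2)$ on this set, and Fisher information is locally bounded. Thus (A3) and (B1) hold.

Let $e_\theta(\xi)=\exp(i\mu\cdot\xi-\xi^\top\Sigma\xi/2)$, for any symmetric $\Sigma$. Exponentials of distinct polynomials without constant term are linearly independent over the polynomials. Hence the functions $e_{\theta_i},\partial_ae_{\theta_i}$ are linearly independent on the unit ball, for distinct $\theta_i$.

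Now $\|g\|_1\ge\sup_{|\xi|\le1}|\hat g(\xi/T)|$ and $\hat f_\theta(\xi/T)=e_{(\mu/T,\Sigma/T^2)}(\xi)$. The rescaled parameters lie in a fixed compact set and are at mutual distances at least $1/(RT^2)$. The Gram determinant argument, in $L^2$ of the unit ball, gives (B2).

For (B3), pass to a subsequence along which the weights converge and each atom either diverges or converges in $\mathbb R^d\times\{\Sigma\succeq0\}$. A diverging Gaussian gives vanishing mass to compact sets, so its weight tends to zero. The limit is a finite mixture of possibly singular Gaussians that equals $f^*$. Linear independence of the $e_\theta$ identifies its mixing measure as $P^*$.

For (B4), write
$$\log\frac{f_\theta}{f^*}(x)=\tfrac12q(x)+O(1+|x|),\qquad q(x)=\min_kx^\top(\Sigma_k^*)^{-1}x-x^\top\Sigma^{-1}x.$$
Let $q_0$ be the maximum of $q$ on $\{x^\top\Sigma^{-1}x=1\}$. If $q_0\le0$, then $\bar F_\theta$ decays faster than any power. If $q_0>0$, then $\bar F_\theta(u)=u^{-1/q_0+o(1)}$. The upper bound follows from the chi-square tail, and the lower bound from a unit ball centred on a maximizing ray. ∎

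### A.3 Proof of Theorem 2

By Theorem 1, Lemma 1 applies with any $b>\lambda$. We may assume $\delta<1/4$. Fix disjoint small balls $B_k$ centred at the $\theta_k^*$.

**First step: consistency.** Choose $j$ with $j/4\ge\lambda+3+(1+\alpha)/2$, and take $R=n^{1/L_j}$. By (3), a posteriori $u_j<n^{-1/4}$.

On $1\le|G|\le2$, the number of atoms outside $\Theta_R$ with weight at least $n^{-1/4}$ is bounded by a Poisson variable of mean $O(R^{-c}\log n)$. For a large fixed $j'$ it exceeds $j'$ with prior probability $o(n^{-\lambda-1})$. A posteriori it is therefore at most $j'$.

Discard the atoms lighter than $n^{-1/4}$. Move each remaining atom in $\Theta_R$ to a kept atom that is at least as heavy and within $R^{-2}$, and renormalize. The result $P'$ has at most $j+j'$ atoms, and
$$W_1(P,P')+\|Pf-P'f\|_1\le C(R^{-1}+Nn^{-1/4}).\tag{9}$$
By (B3), a posteriori $P(B_k)\ge w_k^*/2$ for every $k$. Each $B_k$ then contains an atom of weight at least $c/\log n$. Thus, for every $R\ge\log n$, the $R$-thinning keeps an atom at least this heavy within $R^{-2}$ of each $B_k$. In particular $E_n'$ holds a posteriori.

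**Second step: localization of the heavy atoms.** Take $R=n^\gamma$, with $0<\gamma<\min(\delta/(2L),1/8)$ and $L$ as in Theorem 1. By (4) with $M=n^\delta$, a posteriori $u_{K+1}\le n^\delta\epsilon$.

Apply (5) to the $(\log n)$-thinning with $A=\Theta\setminus\Theta_R$. No atom of $A$ is kept, and $P_0(A)\le n^{-c\gamma}$. So a posteriori no atom outside $\Theta_R$ is heavier than $\epsilon$.

Every atom heavier than $n^\delta\epsilon$ is now within $R^{-2}$ of one of $K$ kept atoms $z_1,\dots,z_K$, with $z_k$ near $B_k$. The other atoms have total mass at most $CNn^\delta\epsilon\le R^{-2}$. Merging the heavy atoms into the $z_k$ gives a measure whose density is within $CR^{-2}$ of $f^*$. If the balls $B_k$ are small enough, Lemma 3 applies at $P^*$ with fixed constants and gives $|z_k-\theta_k^*|\le CR^{-2}$. Hence all atoms heavier than $n^\delta\epsilon$ lie in
$$A'=\bigcup_k\{\theta:|\theta-\theta_k^*|\le Cn^{-2\gamma}\}.$$

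**Third step: no splitting.** Since $P_0(A')\le Cn^{-2\gamma D}$, bound (5) shows that a posteriori the $(\log n)$-thinning keeps every atom of $A'$ heavier than $\epsilon$. It keeps at most one atom in each of the $K$ balls forming $A'$. So exactly $K$ atoms are heavier than $n^\delta\epsilon$.

The remaining mass is at most $CNn^\delta\epsilon$. By Lemma 3, the weights and locations of the $K$ heavy atoms are within $CNn^\delta\epsilon$ of the true ones. This also bounds $W_1(P,P^*)$.

The likelihood does not depend on the ordering of the atoms, so the ordering remains size-biased under the posterior. With probability tending to one, the $K$ heavy atoms come first. As $\delta$ is arbitrary, the claims about $P$ follow.

For the allocations we argue as in [1, Theorem 5]. Given $\sum_{k>K}w_k\le n^{-1/2+\delta/2}$, the prior probability that more than $n^{1/2+\delta}$ observations have labels above $K$ is at most $e^{-\sqrt n}$ for large $n$, by Chernoff's bound. Lemma 1 concludes. ∎

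Corollary 1 follows from Theorem 2 and Proposition 1.

### A.4 Proof of Theorem 3

In this section all constants are uniform in $P^*$, and $\Theta_R=\Theta$.

Represent $P^*$ by $K$ sticks $(v_k^*,\theta_k^*)$, with $v_K^*=1$. The event that the first $K$ sticks of $P$ are within $n^{-2}$ of these has prior mass at least $2n^{-b}$ for a fixed $b$. On it $\|Pf-f^*\|_1\le Cn^{-2}$. The total variation argument of Section 5 gives $Z_n\ge n^{-b}$ with probability tending to one, so Lemma 1 applies uniformly.

**Proof of part 1.** Bound (3) is uniform in $P^*$. The construction leading to (9), with $b$ in place of $\lambda$, gives a measure $P'$ with a bounded number of atoms such that
$$W_1(P,P')+\|P'f-f^*\|_1\le Cn^{-c}.$$
Regard $W_1(P',P^*)$ and $\|\mathcal T(P'f-P^*f)\|^2$ as functions of the weights and of the atoms in $\Theta'$. The first is continuous and semialgebraic, the second is analytic, and they have the same zeros. Łojasiewicz's inequality gives $W_1(P',P^*)^L\le C\|P'f-f^*\|_1$. ∎

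The proof of part 2 takes the rest of the section. The idea is that $m+1$ nearby atoms can be spread apart at almost no cost in likelihood, so the posterior rarely contains them.

**Moment comparison.** For a signed measure $\mu$ on $\Theta$, put
$$\|\mu\|_{(j)}=\sup\Big\{\int g\,d\mu:\|g\|_{C^j}\le1\Big\},\qquad\mathsf m_j(\mu)=\max_{|a|\le j}\Big|\int\theta^a\,d\mu\Big|.$$
Mollifying Lipschitz functions at scale $\rho$ gives $W_1\le C\rho+C\rho^{1-j}\|P-P^*\|_{(j)}$. Hence $W_1^j\le C\|P-P^*\|_{(j)}$, and it suffices to bound $\|P-P^*\|_{(2m-1)}$.

For $S=(s_1,\dots,s_m)\in\Theta^m$ define, with $0/0=0$,
$$\pi_S(\theta)=\prod_k|\theta-s_k|^2,\qquad d_S(\theta)=\max_k|\theta-s_k|,\qquad\mathcal R_S(\mu)=\int\frac{\pi_S}{d_S}\,d\mu.$$

**Lemma 4.** *Let $\mu,\mu^*$ be positive measures on $\Theta$, where $\mu^*$ is supported on $S^*\in\Theta^m$. For every $S\in\Theta^m$,*
$$\|\mu-\mu^*\|_{(2m)}\le C\,\mathsf m_{2m}(\mu-\mu^*),\qquad\|\mu-\mu^*\|_{(2m-1)}\le C\big(\mathsf m_{2m-1}(\mu-\mu^*)+\mathcal R_S(\mu)\big).$$

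*Proof.* Given nodes $z_1,\dots,z_{2m}$, the Kergin interpolant of $g$ [16] is
$$\mathcal Kg(\theta)=\sum_{l=0}^{2m-1}\int_{[z_1,\dots,z_{l+1}]}D^lg(\theta-z_1,\dots,\theta-z_l),$$
where the integrals are over the standard simplices mapped onto the indicated points. It does not depend on the order of the nodes. The remainder after any number of terms is the next term with $\theta$ as its last vertex.

Thus $\mathcal Kg$ has coefficients at most $C\|g\|_{C^{2m-1}}$. Placing the node farthest from $\theta$ last gives the second of the bounds
$$|g-\mathcal Kg|\le C\|g\|_{C^{2m}}\prod_l|\theta-z_l|,\qquad|g-\mathcal Kg|\le C\|g\|_{C^{2m-1}}\frac{\prod_l|\theta-z_l|}{\max_l|\theta-z_l|}.\tag{10}$$
For the first claim, take each point of $S^*$ twice and use $\int\pi_{S^*}d\mu=\int\pi_{S^*}d(\mu-\mu^*)\le C\mathsf m_{2m}$.

For the second, take the nodes $S\cup S^*$ and let $d$ be their diameter. If $d=0$, the claim follows from (10). Otherwise let $\mathcal N=\{d_S\le3d\}$. Outside $\mathcal N$ all distances to the nodes are comparable, so
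$$\pi_{S^*}\le C\pi_S,\qquad|\pi_{S^*}-\pi_S|\le Cd\,\pi_S/d_S.$$
The polynomial $\pi_{S^*}-\pi_S$ has degree at most $2m-1$, coefficients $O(d)$, and a nonpositive integral under $\mu^*$. Its integral under $\mu$ is therefore at most $Cd\,\mathsf m_{2m-1}$. It follows that
$$\int_{\mathcal N}(\pi_S+\pi_{S^*})\,d\mu\le Cd\,(\mathsf m_{2m-1}+\mathcal R_S(\mu)).$$
For $\|g\|_{C^{2m-1}}\le1$, the remainder in (10) vanishes on $S^*$. It is at most $C(\pi_S+\pi_{S^*})/d$ on $\mathcal N$, and at most $C\pi_S/d_S$ elsewhere. Integration concludes. ∎

Let $\mu=P-P^*$. By (C3), for every $\eta>0$ we have $\mathsf m_{2K}(\mu)\le\eta\|\mu\|_{(2K)}+C_\eta\|\mu f\|_1$. For small $\eta$, Lemma 4 gives $\|\mu\|_{(2K)}\le C\|\mu f\|_1$. By Lemma 1, a posteriori
$$\|P-P^*\|_{(2K)}\le C\epsilon.\tag{11}$$

**Lemma 5.** *Fix $B>0$. With probability tending to one, all $P,P'$ within $B\epsilon$ of $P^*$ in $\|\cdot\|_{(2K+1)}$ satisfy*
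$$|\ell(P)-\ell(P')|\le Cn\epsilon\,\|P-P'\|_{(2K+1)}.$$

*Proof.* Let $\xi_n(\theta)=\sum_i(f_\theta(X_i)/f^*(X_i)-1)$. This process and its derivatives are centred. By (C2) and Sobolev embedding, $\mathbb E\|\xi_n\|_{C^{2K+1}}^2\le Cn$. With probability tending to one, therefore,
$$\|\xi_n\|_{C^{2K+1}}\le n\epsilon,\qquad\max_iH(X_i)\le n^{1/3},\qquad\sum_iH(X_i)^2\le Cn.$$
Put $g=Pf/f^*-1$ and $g'=P'f/f^*-1$. Then $|g|,|g'|\le B\epsilon H$, which is at most $1/2$ at the data. Use
$$|\log(1+g)-\log(1+g')-(g-g')|\le2|g-g'|\max(|g|,|g'|),$$
together with $|g-g'|\le H\|P-P'\|_{(2K+1)}$ and $\sum_i(g-g')(X_i)=\int\xi_n\,d(P-P')$. ∎

**Moving a group of atoms.** Fix orthonormal coordinates $\theta=(x,y)\in\mathbb R\times\mathbb R^{D-1}$. A *group* is a positive measure $Q=\sum_{i=0}^mw_i\delta_{(x_i,y_i)}$ with $x_0<\dots<x_m$ and atoms in a fixed bounded set. Put
$$p(x)=\prod_i(x-x_i),\qquad r(Q)=x_m-x_0,\qquad h(Q)=\min_iw_i\,p'(x_i)^2.$$
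The norm $\|\cdot\|$ of a polynomial is the Euclidean norm of its coefficients. A polynomial is *bounded* if its degree and norm are at most $C$.

For $\varphi$ of degree at most $m$ and a multi-index $b$, let $I_Q(\varphi,b)$ be the polynomial of degree at most $m$ that takes the value $\varphi(x_i)y_i^b$ at each $x_i$. Define
$$\|\varphi\|_Q=\max_{|b|\le2m+1}\|I_Q(\varphi,b)\|,\qquad B_Q=\{\varphi:\|\varphi\|_Q\le1\},\qquad s(Q)=\max_{\varphi\in B_Q}\varphi(x_0).$$
Since $\|\varphi\|_Q\ge\|\varphi\|$, we have $s(Q)\le C$. The quantity $s(Q)$ is small when a curve through the atoms has to bend sharply.

**Lemma 6.** *Suppose that $\int\phi^2dQ\le\epsilon'\|\phi\|^2$ for every polynomial $\phi(\theta)$ of degree at most $3m+1$ that vanishes on a given set of at most $m$ points. Then*
$$\sqrt{h(Q)/\epsilon'}\le C\,(s(Q)+r(Q)).$$

*Proof.* These polynomials form a subspace of codimension at most $m$, and $L^2(Q)$ has dimension $m+1$. Take a unit vector $g\in L^2(Q)$ orthogonal to the image of the orthogonal complement of that subspace. Then $|\int g\phi\,dQ|\le\sqrt{\epsilon'}\|\phi\|$ for all $\phi$ of degree at most $3m+1$.

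Define $\psi$, of degree at most $m$, by $\psi(x_i)=w_ig_ip'(x_i)/\sqrt{\epsilon'}$. The $l$-th Newton coefficient of $I_Q(\psi,b)$ is $\int g\,y^b\prod_{k>l}(x-x_k)\,dQ/\sqrt{\epsilon'}$, so $\|\psi\|_Q\le C$. Consequently $|\psi(x_i)|\le C(s(Q)+r(Q))$. Finally,
$$1=\sum_iw_ig_i^2\le(m+1)\,\epsilon'\max_i\psi(x_i)^2/h(Q).\qquad∎$$

**Proposition 2.** *There are $\omega_0,C>0$ with the following property. For $0<r\le u$, $\omega\le\omega_0$ and $\epsilon'>0$, let*
$$\mathcal A=\{Q:\ r(Q)\le r,\ \ u\le\omega s(Q),\ \ h(Q)\le\epsilon's(Q)^2\}.$$
*Call $Q'$ a neighbour of $Q$ if its atoms are within $C\omega$ of those of $Q$, its weights are at least $h(Q)/C$, and $\mathsf m_{2m+1}(Q'-Q)\le C\epsilon'\omega$. Let $F,F'\ge0$ be measurable, with $F(Q)\le F'(Q')$ whenever $Q\in\mathcal A$ and $Q'$ is a neighbour of $Q$. Then*
$$\int_{\mathcal A}F\,d\nu\le C\,\frac ru\int F'\,d\nu.$$

*Proof.* Call $\psi\in B_Q$ *admissible* for $Q$ if $\sigma:=\psi(x_0)\ge s(Q)/2$. If $\psi^*$ attains $s(Q)$, every element of $\frac34\psi^*+\frac14B_Q$ is admissible. Admissible polynomials thus fill at least a fraction $4^{-m-1}$ of the volume $|B_Q|$. In the first three steps, fix $Q\in\mathcal A$ and an admissible $\psi$.

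*First step: a curve through the atoms.* On the complex disc $\mathbb D=\{|z-x_0|\le3u\}$ we have $|\psi-\sigma|\le Cu\le\sigma/2$, if $\omega_0$ is small. Let $\chi_a=I_Q(\psi,e_a)$ for $a\le D-1$, and let $\gamma=\chi/\psi$. The curve $y=\gamma(x)$ passes through the atoms, and $|\gamma-y_0|\le Cu/\sigma\le C\omega$ on $\mathbb D$.

For $\varphi\in B_Q$ and $|b|\le2m+1$ there are bounded polynomials $v_{b'}$ such that
$$\varphi\gamma^b=I_Q(\varphi,b)+\frac p\psi\sum_{|b'|<|b|}v_{b'}\gamma^{b'}.\tag{12}$$
Indeed, $\chi_aI_Q(\varphi,b)-\psi I_Q(\varphi,b+e_a)$ is bounded and vanishes at every $x_i$. It therefore equals $pv$ with $v$ bounded, and (12) follows by induction on $|b|$.

We draw two consequences. First, apply (12) twice with $\varphi=\psi$. This writes $\psi^3\gamma^b$ as a bounded polynomial plus $p^2/\psi$ times a bounded holomorphic function on $\mathbb D$. The latter term is $O(u^{2m+2}/\sigma)$. Cauchy's estimate gives
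$$\big|(x^k\psi^3\gamma^b)^{(2m+1)}\big|\le C\quad\text{on }[x_0-2u,x_0+2u],\qquad k+|b|\le2m+1.\tag{13}$$

Second, let $Q'$ be a group on the curve with abscissae in this interval. The last term of (12) is $O(u^{m+1}/\sigma)$ on $\mathbb D$, so its divided differences of order at most $m$ at these abscissae are $O(1)$. Hence $\|\varphi\|_{Q'}\le C\|\varphi\|_Q$ for all $\varphi$. In particular $\|\psi\|_{Q'}\le C$. Since also $I_{Q'}(\psi,e_a)=\chi_a$, the same argument applies with $Q$ and $Q'$ exchanged. Thus
$$\|\psi\|_{Q'}\le C_1,\qquad|B_{Q'}|\le C|B_Q|.\tag{14}$$

*Second step: the move.* Let $\tilde Q=\sum_i\tilde w_i\delta_{x_i}$ with $\tilde w_i=w_i/\psi(x_i)^3$, and let $M_l$ be its moments. It is $M_0$ times the spectral measure, at the first basis vector, of a Jacobi matrix of order $m+1$. Add $t\in[-u,u]$ to the last diagonal entry, and call the resulting measure $\tilde Q_t=\sum_i\tilde w_i^t\delta_{x_i^t}$.

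By Weyl's inequality, $|x_i^t-x_i|\le u$. The moments $M_0,\dots,M_{2m}$ do not change, while $M_{2m+1}$ increases by $t\tilde h$. Here $\tilde h$ is the squared norm of the monic orthogonal polynomial of degree $m$:
$$\tilde h=\Big(\sum_i\frac1{\tilde w_ip'(x_i)^2}\Big)^{-1}\asymp\frac{h(Q)}{\sigma^3}.$$
It depends only on $M_0,\dots,M_{2m}$. The same formula at time $t$ therefore gives $\tilde w_i^t\ge\tilde h/C$. Define
$$Q_t=\sum_i\tilde w_i^t\,\psi(x_i^t)^3\,\delta_{(x_i^t,\gamma(x_i^t))}.$$
For $g=x^k\psi^3\gamma^b$, Hermite interpolation at the $2m+2$ points $x_i,x_i^t$ yields
$$\int x^ky^b\,d(Q_t-Q)=t\tilde h\;g[x_0,\dots,x_m,x_0^t,\dots,x_m^t].$$
By (13), this is at most $Cuh(Q)/s(Q)^3\le C\epsilon'\omega$ in modulus. So $Q_t$ is a neighbour of $Q$.

*Third step: the Jacobian.* For fixed $\psi$, the variables $(M_0,\dots,M_{2m+1},\chi)$ are injective coordinates on the groups with all $\psi(x_i)>0$. The move translates $M_{2m+1}$ and fixes the other coordinates.

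Let $V=\prod_{i<l}(x_l-x_i)$. The map $(\tilde w,x)\mapsto M$ has Jacobian $V^4\prod_i\tilde w_i$. The Hankel determinant $\mathsf H=\det(M_{i+l})_{i,l\le m}$ equals $V^2\prod_i\tilde w_i$. For each $a$, the map from $\chi_a$ to the $a$-th coordinates of the $y_i$ has Jacobian $V/\prod_i\psi(x_i)$. In these coordinates $\nu$ therefore has density
$$k_\psi=\mathsf H^{-2}\,V^{D-1}\prod_i\psi(x_i)^{1-D}.$$
Along the move, $\mathsf H$ is constant and $\psi(x_i^t)\asymp\sigma$. Moreover $V^2$ is the discriminant of a characteristic polynomial that is affine in $t$, so it is a polynomial in $t$ of degree at most $2m$. By scaling and compactness, every such polynomial $q$ satisfies $|q(0)|^\beta\le Cu^{-1}\int_{-u}^u|q|^\beta$, with $\beta=(D-1)/2$. Hence
$$k_\psi(Q)\le\frac Cu\int_{-u}^uk_\psi(Q_t)\,dt.\tag{15}$$

*Fourth step: averaging.* Now fix only $\psi$, and let $\mathcal A_\psi$ be the set of $Q\in\mathcal A$ for which it is admissible. Put
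$$\Gamma_\psi(Q')=F'(Q')\,\mathbf 1\{\|\psi\|_{Q'}\le C_1\}/|B_{Q'}|.$$
By (14) and (15), every $Q\in\mathcal A_\psi$ satisfies
$$\frac{k_\psi(Q)F(Q)}{|B_Q|}\le\frac Cu\int_{-u}^u(k_\psi\Gamma_\psi)(Q_t)\,dt.$$
Consider a line on which only $M_{2m+1}$ varies, parametrized by $t$. On it the trace $\sum_ix_i$ equals $t$ plus a constant. For groups with $r(Q)\le r$, the trace is within $(m+1)r$ of $(m+1)M_1/M_0$, which is fixed on the line. So $\mathcal A_\psi$ meets the line inside a $t$-interval of length $Cr$. Fubini's theorem gives
$$\int_{\mathcal A_\psi}\frac{F(Q)}{|B_Q|}\,\nu(dQ)\le C\,\frac ru\int\Gamma_\psi\,d\nu.$$
Integrate over $\psi\in\mathbb R^{m+1}$. The left side becomes at least $4^{-m-1}\int_{\mathcal A}F\,d\nu$, and the integral on the right becomes $C_1^{m+1}\int F'\,d\nu$. ∎

**Proof of part 2.** *First step: localization.* Link two true atoms if their distance is at most $r_0/K$. Each connected class has at most $m$ atoms. Fix $r_1\le r_0/(4K)$ such that $p_0\ge c$ within $2r_1$ of $\Theta_0$. Let $U_l$ be the $r_1$-neighbourhood of class $l$, and let $\mu_l,\mu_l^*$ be the restrictions of $P,P^*$ to $U_l$.

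Let $\mathcal G$ be the event that (11) holds and all but $N$ atoms of $P$ have total mass at most $n^{-3}$. It holds a posteriori. Test (11) against $\prod_k|\theta-\theta_k^*|^2$, and against polynomials multiplied by smooth cutoffs. On $\mathcal G$ this gives
$$P\Big(\Theta\setminus\bigcup_lU_l\Big)\le C\epsilon,\qquad\mathsf m_{6m+2}(\mu_l-\mu_l^*)\le C\epsilon.\tag{16}$$

By compactness there is a finite family of coordinate systems with the following property. For any $m+1$ points, one of the systems satisfies $|x_i-x_k|\ge c|\theta_i-\theta_k|$ for all pairs.

*Second step: exclusion of redundant groups.* Put $\Lambda=(\log n)^{m+3}$ and $\Lambda'=\Lambda(\log n)^4$. Work on $1\le|G|\le2$. Call a group $Q$ of $m+1$ atoms of $G$ *bad* if it lies in a single $U_l$ and $h(Q)\ge\Lambda'\epsilon\,r(Q)$ in one of the coordinate systems. We show that a posteriori there is no bad group.

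Since $h(Q)\le Cr(Q)^2$, a bad group has $r(Q)\ge\epsilon$ and $h(Q)\ge1/n$. Fix a coordinate system and one of the $O(\log n)$ dyadic ranges $r/2<r(Q)\le r$.

On $\mathcal G$, (16) gives the hypothesis of Lemma 6 with $\epsilon'=C\epsilon$ and the atoms of class $l$. In particular $h(Q)\le C\epsilon$, and so
$$\Lambda'r\le Ch(Q)/\epsilon\le C\sqrt{h(Q)/\epsilon}\le C(s(Q)+r).$$
For large $n$ this implies $s(Q)\ge c\Lambda'r$ and $h(Q)\le C\epsilon s(Q)^2$. Thus $Q\in\mathcal A$, with $u=\Lambda r$, $\omega=C(\log n)^{-4}$ and $\epsilon'=C\epsilon$.

Replace $Q$ by a neighbour $Q'$, leaving $G'=G-Q$ unchanged. The new atoms lie where $p_0\ge c$ and have weights at least $n^{-2}$. Lemma 4, with $m+1$ in place of $m$ and $S$ the support of $Q'$, gives
$$\|Q'-Q\|_{(2m+1)}\le C\epsilon\omega\le C/(n\epsilon).$$
The same bound holds for the change in the normalized measure. On the event of Lemma 5, $\ell$ therefore changes by at most $C$.

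For fixed $G'$, write $e(Q)=e^{\ell(P)}e^{-|Q|}\prod_ip_0(\theta_i)$, where $P$ is the normalization of $Q+G'$. Apply Proposition 2 to the following functions.

- $F(Q)=e(Q)$ if $Q$ is bad in the chosen system and range, $1\le|Q+G'|\le2$ and $P\in\mathcal G$. Otherwise $F(Q)=0$.
- $F'(Q')=Ce(Q')$ if all weights of $Q'$ are at least $n^{-2}$ and $G'$ has at most $N$ atoms of weight at least $n^{-2}$. Otherwise $F'(Q')=0$.

Take expectations over $G'$ and use (2) on both sides. For any $G$, at most $(N+m+1)^{m+1}$ tuples of atoms satisfy the conditions defining $F'$. We obtain
$$\mathbb E\big[e^{\ell}\,\mathbf 1\{\mathcal G,\ 1\le|G|\le2\}\,\#\{\text{bad groups in this system and range}\}\big]\le\frac{C(N+m+1)^{m+1}}{\Lambda}\,Z_n.$$
Divide by $Z_n$ and sum over systems and ranges. The posterior probability that $\mathcal G$ holds and a bad group exists is $O(1/\log n)$.

*Third step: conclusion.* Suppose that $\mathcal G$ holds and no group is bad. Consider those of the $N$ heaviest atoms that lie in $U_l$. If there are at most $m$ of them, let $S$ contain them all. Otherwise let $S$ be an $m$-subset maximizing $\prod_iw_i\prod_{i<k}|\theta_i-\theta_k|^2$.

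Let $(w,\theta)$ be another of these atoms, and let $Q$ be the group it forms with $S$. Choose coordinates in which abscissae are separated proportionally to distances. Maximality of $S$ gives
$$w\,\pi_S(\theta)=\min_iw_i\prod_{k\ne i}|\theta_i-\theta_k|^2\le Ch(Q)\le C\Lambda'\epsilon\,r(Q)\le C\Lambda'\epsilon\,d_S(\theta).$$
Summing over atoms, $\mathcal R_S(\mu_l)\le CN\Lambda'\epsilon+Cn^{-3}$. Lemma 4 and (16) now give
$$\|P-P^*\|_{(2m-1)}\le CN\Lambda'\epsilon\le C\,\frac{(\log n)^{m+10}}{\sqrt n}.$$
Since $W_1(P,P^*)^{2m-1}\le C\|P-P^*\|_{(2m-1)}$, the theorem follows. ∎
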